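# Conjunctive Languages Are Not Closed under Complement: Lower Bounds for Grammars and Temporal Description Logics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the languages of conjunctive grammars (context-free grammars with intersection) are not closed under complement. Hence Boolean grammars, which also have negation, are strictly more expressive. We further give a context-free language that has no unambiguous conjunctive or Boolean grammar, and a language decidable in logarithmic space that has no Boolean grammar at all. The three results are unconditional and follow from one information-theoretic theorem about where a grammar has to split its input. As a consequence, queries in the future fragment of temporal $\mathcal{EL}$ over logs of events are not closed under negation.

## 1 Introduction

Ontology-mediated query answering uses a logical theory, the TBox, to derive facts that are not stored in the data. For timestamped data, a natural ontology language is the temporal extension of the description logic $\mathcal{EL}$ studied by Gutiérrez-Basulto, Jung and Kontchakov [6]. Bourgaux, Gnatenko and Thomazo [3] showed that the sets of delays definable in its future fragment are exactly the sets of word lengths of unary *conjunctive languages*. Conjunctive grammars [13] are context-free grammars whose rules may intersect languages, and *Boolean grammars* [14] allow negation as well. The correspondence extends to arbitrary alphabets when the TBox can react to a log of events (Section 5.2).

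**Example 1.** A log consists of events $\mathsf{call}$ and $\mathsf{ret}$, visible to all processes. An idle process reacts to a call by starting a subprocess, and can accept a return when that subprocess is idle. With a rigid role $\mathsf{sub}$, and with $\bigcirc$ meaning "at the next instant", we write:

$$
\begin{aligned}
&\mathsf{Idle}\sqcap\mathsf{call}\sqsubseteq\bigcirc\mathsf{Wait} &&\mathsf{Wait}\sqsubseteq\exists\mathsf{sub}.\mathsf{Idle}\\
&\exists\mathsf{sub}.\mathsf{Idle}\sqsubseteq\mathsf{Ready} &&\mathsf{Ready}\sqcap\mathsf{ret}\sqsubseteq\bigcirc\mathsf{Idle}
\end{aligned}
$$

A process that starts idle is entailed to be idle at the end exactly when the log is well nested. Another TBox recognises the logs that are *not* well nested, since they too form a context-free language.

Can the negation of such a query always be expressed? Equivalently, are conjunctive languages closed under complement? This question is on Okhotin's list of open problems [16, 19]. The list also asks whether there are inherently ambiguous languages for these grammars, and for languages of low complexity that have no Boolean grammar.

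The common obstacle has been the lack of a lower-bound method. The *linear* conjunctive grammars are equivalent to one-way real-time cellular automata [15], for which Terrier [20] gave a counting argument. General conjunctive grammars are harder to analyse: they generate P-complete languages [18] and nonregular unary languages [7]. As Makarov [11, Section 4] discusses, the known way to exclude a language is to show that it needs more time or space than parsing does. That approach cannot distinguish a language from its complement.

We develop a lower-bound method for general conjunctive and Boolean grammars and use it to prove the following.

1. Some conjunctive language has a complement that is not conjunctive (Theorem 9).
2. Some context-free language has no unambiguous Boolean grammar, and so no unambiguous conjunctive grammar (Theorem 10).
3. Some language in $\mathrm{DSPACE}(\log n)$ has no Boolean grammar (Theorem 11).

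In Section 3 we define random words that encode $K$ bits, each associated with its own range of distances from the ends of the word. We show that the last steps of a parse learn almost nothing about a bit unless they split the word in the associated range. A fixed grammar has few such splits available, while $K$ is arbitrary. Section 4 constructs three languages that combine the $K$ bits. Section 5 derives the separations and their consequences for temporal queries. The appendix contains the full proof of the main technical theorem.

Several ingredients come from earlier work. Our count of short splits is an entropy version of Terrier's argument and of the simultaneous-message bound for addressing functions of Babai, Gál, Kimmel and Lokam [1]. For long splits we combine the Chebyshev approximation of OR [12] with the Cauchy–Schwarz method of Babai, Nisan and Szegedy [2]. Evaluating circuits by a conjunctive grammar is an idea of Okhotin [18]. Communication and data-structure lower bounds have recently given separations for other formalisms, namely picture languages [4] and parsing expression grammars [8].

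## 2 Preliminaries

We write $[n]=\{1,\dots,n\}$, $w^R$ for the reversal of a word $w$, and $w|j$ for its prefix of length $j$. Logarithms are to base 2.

### 2.1 Conjunctive and Boolean grammars

**Syntax and semantics.** A *Boolean grammar* has a finite set $N$ of nonterminals, a start symbol $\mathcal S$, an alphabet $\Sigma$, and finitely many rules

$$\mathcal A\to\alpha_1\ \&\cdots\&\ \alpha_p\ \&\ \neg\beta_1\ \&\cdots\&\ \neg\beta_{p'},$$

where the $\alpha$'s and $\beta$'s are words over $N\cup\Sigma$. The rule says that a word generated by every $\alpha$ and by no $\beta$ is generated by $\mathcal A$. We write $L(\mathcal A)$ for the language of $\mathcal A$, and $L(G)=L(\mathcal S)$.

A grammar without negation is *conjunctive*, and its languages are the least ones closed under its rules. For the semantics of general Boolean grammars see [9, 14]. We only need the normal form below.

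A grammar is *unambiguous* [17] if every word satisfies at most one rule of each nonterminal, and every word has at most one factorisation according to each conjunct, positive or negative. We only use the second condition.

**Normal form.** A grammar is in *binary normal form* if every rule is of one of three kinds:

- $\mathcal A\to\sigma$ with $\sigma\in\Sigma$;
- a conjunction of one or more conjuncts $\mathcal{BC}$, zero or more conjuncts $\neg\mathcal{BC}$, and $\neg\varepsilon$, where $\mathcal B,\mathcal C\in N$ (the conjunct $\neg\varepsilon$ is omitted in conjunctive grammars);
- $\mathcal S\to\varepsilon$, provided that $\mathcal S$ occurs in no right-hand side.

For a word $w$ of length at least 2, the set of nonterminals generating $w$ is then a function of the set of pairs $(\mathcal B,\mathcal C)$ with $w\in L(\mathcal B)L(\mathcal C)$. For conjunctive grammars this function is monotone.

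**Theorem 2** ([9, 13, 14, 17]). *Every Boolean grammar has an equivalent grammar in binary normal form. The latter can be chosen conjunctive if the former is conjunctive, and unambiguous if the former is unambiguous.*

### 2.2 Entropy

We use the chain rule and subadditivity of the Shannon entropy $H$, and two further standard facts [5]. First, by Jensen's inequality,

$$H(X\mid W)\ \ge\ -\log\sum_{\omega}\max_x\Pr[X=x,\ W=\omega].\tag{1}$$

Second, let $X$ take values in $\{0,1\}^h$, and replace $X$ by a uniform variable independent of $W$. By Pinsker's inequality, the probability of any event determined by $(X,W)$ changes by at most

$$\sqrt{\tfrac{\ln 2}{2}\,\bigl(h-H(X\mid W)\bigr)}.\tag{2}$$

## 3 Where a grammar has to split its input

In this section we state the tool from which all our lower bounds follow. We first describe the words to which it applies.

### 3.1 Test words

Fix integers $K,h\ge1$, and let $n\ge2$ range over the powers of two. Asymptotic notation refers to $n\to\infty$ with all other parameters and the grammar fixed. Put $j_i=20^i$ for $0\le i\le K$, and for $i\in[K]$ put

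$$s_i=n^{j_i/10},\qquad k_i=\log s_i.$$

Let $J=j_K$ and $k=k_K$. The elements of $[K]$ are called *scales*. The construction has two variants: in the *deep* variant $J_i=J$, and in the *flat* variant $J_i=j_i$.

A *table* of scale $i$ is a tuple $u=(u_j)_{j_i\le j\le J_i}$ of maps $u_j\colon[n]^j\to\{0,1\}$. The values of $u_j$ are its *entries of level $j$*. For two tables of scale $i$, let

$$\langle u,v\rangle=\bigoplus_{e\in[n]^{J_i}}\ \prod_{j=j_i}^{J_i}u_j(e|j)\,v_j(e|j).$$

In the flat variant this is the usual inner product modulo 2.

An *instance* consists of:

- two words $x,y\in\{0,1\}^k$;
- for every scale $i$, *address* $\alpha\in\{0,1\}^{k_i}$ and $\mu\in[h]$, a *left table* $u^{i,\alpha,\mu}$ and a *right table* $v^{i,\alpha,\mu}$ of scale $i$.

The prefixes of $x$ and $y$ select tables at every scale, and we define

$$Y_i=\bigl(\langle u^{i,\,x|k_i,\,\mu},\ v^{i,\,y|k_i,\,\mu}\rangle\bigr)_{\mu\in[h]}\in\{0,1\}^h.$$

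Let $Z_i=1$ if $Y_i=1^h$, and $Z_i=0$ otherwise. Put $q=2^{-h}$. Since $s_i\le n^{j/10}$ whenever $j\ge j_i$, an instance has $O(n^{1.1j})$ entries of level $j$.

**Definition 3.** A *layout* assigns to every instance, for every $n$, a *test word*

$$w=x\,U_1U_2\cdots U_J\,\bigl(y\,V_1V_2\cdots V_J\bigr)^R$$

such that:

- $U_j$ depends only on the entries of level $j$ of the left tables;
- $V_j$ depends only on the entries of level $j$ of the right tables;
- $|U_j|=|V_j|=\rho_j$, where $\rho_j=O(n^{1.1j}\log n)$ does not depend on the instance.

A layout is deep or flat according to the variant used. All probabilities refer to a uniformly random instance.

### 3.2 Cuts and zones

Fix a Boolean grammar $G$ in binary normal form. Let $P$ be the set of pairs $(\mathcal B,\mathcal C)$ such that $\mathcal{BC}$ or $\neg\mathcal{BC}$ is a conjunct of $G$. All our languages are infinite, so we assume $P\neq\emptyset$. Fix also an integer $t\ge1$, and take $n$ large enough that $t\le k$.

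For $0\le a,b<t$, let $w_{a,b}$ be $w$ without its first $a$ and last $b$ symbols. The *frame* $\mathsf{fr}(w)$ consists of the first $t$ and the last $t$ symbols of $w$.

A *cut* is a position between two consecutive symbols of $w$. Its *depth* is the length of the shorter of its two sides. Let $D_j=k+\rho_1+\dots+\rho_j$.

- *Ring $j$* consists of the cuts with depth in $(D_{j-1},D_j]$.
- *Zone $0$* consists of the cuts with depth in $[t,D_1]$.
- For $i\in[K]$, *zone $i$* is the union of the rings $j$ with $j_{i-1}<j\le j_i$.

The zones partition the cuts of depth at least $t$.

An *item* is a tuple $(a,b,\mathcal B,\mathcal C)$ with $0\le a,b<t$ and $(\mathcal B,\mathcal C)\in P$. The number of items is

$$m=t^2|P|.$$

A cut of depth at least $t$ *witnesses* this item if it divides $w_{a,b}$ into a word of $L(\mathcal B)$ followed by a word of $L(\mathcal C)$. Let $R_i$ be the set of items witnessed by some cut in zone $i$.

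**Lemma 4.** *There is a function $\Phi$, depending only on $G$ and $t$, such that $w\in L(G)$ iff $\Phi(\mathsf{fr}(w),R_0\cup\dots\cup R_K)=1$. If $G$ is conjunctive, then $\Phi$ is monotone in its second argument.*

*Proof.* Given the frame and a set $R$ of items, we compute sets $N_{a,b}\subseteq N$ in order of decreasing $a+b$. Mark a pair $(\mathcal B,\mathcal C)\in P$ for $(a,b)$ if one of the following holds:

- $(a,b,\mathcal B,\mathcal C)\in R$;
- for some $p$ with $a<p<t$, the symbols $a+1,\dots,p$ of $w$ form a word of $L(\mathcal B)$, and $\mathcal C\in N_{p,b}$;
- the symmetric condition holds at the right end.

Let $N_{a,b}$ contain the nonterminals having a rule whose positive pairs are all marked and whose negative pairs are all unmarked. Output 1 iff $\mathcal S\in N_{0,0}$.

When $R=R_0\cup\dots\cup R_K$, the three conditions cover all cuts of $w_{a,b}$. By induction, $N_{a,b}$ is then the set of nonterminals generating $w_{a,b}$. Without negation, every step is monotone in $R$. ∎

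The next theorem says that, apart from $R_i$, the arguments of $\Phi$ carry almost no information about $Z_i$. For an event $E$ and a scale $i$, put

$$\Delta_i(E)=\bigl|\Pr[E,\ Z_i=1]-q\Pr[E]\bigr|,\qquad \eta=2\sqrt{|N|\,t\,2^{-t}}.$$

Let $W_i$ be the tuple of all $Z_{i'}$ and $R_{i'}$ with $i'\in[K]\setminus\{i\}$, and let $W_i^+=(W_i,R_0,\mathsf{fr}(w))$.

**Theorem 5** (Independence). *Suppose that the layout is deep, or that it is flat and $G$ is unambiguous. The following statements hold for every scale $i$.*

*(i) $\Delta_i(E)=o(1)$, uniformly over all events $E$ determined by $W_i$.*

*(ii) For all sufficiently large $n$, $\Delta_i(E)\le\eta$ for every event $E$ determined by $W_i^+$.*

The bound $\eta$ does not depend on $K$ or $h$, and it decreases exponentially in $t$. The number $m$ of items grows only quadratically in $t$.

Intuitively, let the two addresses of scale $i$ range over all $s_i^2$ pairs. The resulting values of $Y_i$ form an almost uniform matrix.

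The cuts before zone $i$ are too few to reveal this matrix. What they contribute for all pairs of addresses together can be written with at most $(\eta^2+o(1))s_i^2$ bits.

The cuts after zone $i$ are numerous. However, the existence of a witness among $\rho$ cuts is approximated by a polynomial of degree about $\sqrt\rho$, and level $j$ of the tables makes $\langle u,v\rangle$ too hard for such polynomials in ring $j+1$. For an unambiguous grammar an item has at most one witness, so no approximation is needed and one level suffices. The proof is in Appendix A.

## 4 Three witness languages

We now show that simple combinations of $Z_1,\dots,Z_K$ can be recognised by devices that do not depend on $K$.

In the grammars below, $\mathcal W$ generates all words. For a nonterminal $\mathcal X$, the nonterminal $\overline{\mathcal X}$ generates the reversal of $L(\mathcal X)$, by the mirror images of the rules. Both grammars contain the rules

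$$\mathcal E\to 0\,\mathcal E\,0\ \mid\ 1\,\mathcal E\,1\ \mid\ \mathcal W\,\mathtt{@}.$$

Thus $L(\mathcal E)$ consists of the words $\alpha\,z\,\mathtt{@}\,\alpha^R$ with $\alpha$ binary and $z$ arbitrary.

### 4.1 A conjunctive language

**Lemma 6.** *There is a conjunctive language $L_\vee$ such that, for all $K$ and $h$, some deep layout has the following property: a test word belongs to $L_\vee$ iff $Z_i=1$ for some $i$.*

*Proof.* The alphabet is $\{0,1,\mathtt{@},\mathtt{!},\#,\mathtt{;},\top,\bot\}$, and $L_\vee$ is generated by

$$
\begin{aligned}
\mathcal S&\to\mathcal E\,\mathcal O\,\overline{\mathcal E}\\
\mathcal O&\to\mathtt{!}\,\mathcal O\,\mathtt{!}\ \mid\ \mathtt{!}\,\mathcal T\,\mathtt{!}\\
\mathcal T&\to\top\,\mathcal W\,\top\ \mid\ \mathcal J_1\,\mathcal F\,\overline{\mathcal J_1}\ \mid\ \mathcal J_2\,\mathcal F\,\overline{\mathcal J_2}\\
\mathcal F&\to\bot\,\mathcal W\ \mid\ \mathcal W\,\bot\ \mid\ \mathcal J_1\,\mathcal T\,\overline{\mathcal J_1}\ \&\ \mathcal J_2\,\mathcal T\,\overline{\mathcal J_2}\\
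\mathcal J_1&\to0\,\mathcal J_1\,0\ \mid\ 1\,\mathcal J_1\,1\ \mid\ \mathtt{;}\,\mathcal W\,\#\\
\mathcal J_2&\to0\,\mathcal J_2\ \mid\ 1\,\mathcal J_2\ \mid\ \mathtt{;}\,\mathcal J_1
\end{aligned}
$$

Here $L(\mathcal J_1)$ consists of the words $\gamma\,\mathtt{;}\,z\,\#\,\gamma^R$ with $\gamma$ binary, and $L(\mathcal J_2)=\{0,1\}^*\,\mathtt{;}\,L(\mathcal J_1)$.

**Circuits.** We compute $Z_i$ by a circuit $C_i$ of binary NAND gates. It has an input gate $\mathrm{in}(\mu,e)$ for every $\mu\in[h]$ and $e\in[n]^j$ with $j_i\le j\le J$. This gate carries the product of the entries at $e$ of the selected left and right tables with index $\mu$. The circuit computes

$$
\mathrm{val}(\mu,e)=\mathrm{in}(\mu,e)\wedge\bigoplus_{c\in[n]}\mathrm{val}(\mu,ec)\quad(|e|<J),\qquad
\mathrm{val}(\mu,e)=\mathrm{in}(\mu,e)\quad(|e|=J),
$$

and outputs $\bigwedge_\mu\bigoplus_{e\in[n]^{j_i}}\mathrm{val}(\mu,e)$.

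For $e\in[n]^j$, assign level $j$ to $\mathrm{in}(\mu,e)$, to the gates of the conjunction defining $\mathrm{val}(\mu,e)$, and to the gates of the sum in which $\mathrm{val}(\mu,e)$ is a summand. Assign level $j_i$ to the gates of the final conjunction. There are $O(n^j)$ gates of level $j$. We list the gates by increasing level, starting with the output gate, so that every gate precedes its arguments.

**Layout.** Take a copy of $C_i$ for every scale $i$ and address $\alpha$. Give the non-output gates of all copies distinct binary names of one common length $O(\log n)$. The *record* of a gate is a head followed by a body.

- The head is $\mathtt{@}\,\alpha^R\,\mathtt{!}^i$ for the output gate of copy $(i,\alpha)$, and $\#\gamma^R$ for the gate named $\gamma$.
- The body of a NAND gate with arguments named $\gamma_1,\gamma_2$ is $\gamma_1\mathtt{;}\gamma_2\mathtt{;}$.
- The body of the input gate $\mathrm{in}(\mu,e)$ in copy $(i,\alpha)$ is $\top$ if the entry of $u^{i,\alpha,\mu}$ at $e$ is 1, and $\bot$ otherwise.

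The word $U_j$ lists the records of the gates of level $j$, copy after copy, each copy in the order fixed above. The word $V_j$ is defined in the same way from the right tables. Their length is $O(n^{1.1j}\log n)$, so this is a deep layout.

**Correctness.** The first record has a head beginning with $\mathtt{@}$, and no body ends in a digit. Hence, in the right half of $w$, the symbol $\#$ is never followed by a digit, and $\mathtt{@}$ is followed by a digit only just before the final $y^R$. So for a name $\gamma$, the factor $\#\gamma^R$ occurs in $w$ only as the head of $\gamma$ in the left half. Likewise, a factor in $\mathtt{@}\{0,1\}^*\mathtt{!}$ occurs only at the beginning of the head of an output gate in the left half. The mirror statements hold for the right half.

Fix $i$ and addresses $\alpha,\beta$, and evaluate $C_i$ on the left tables with address $\alpha$ and the right tables with address $\beta$. For a gate $g$, let $z_g$ be the factor of $w$ that begins with the body of $g$ in the left copy $(i,\alpha)$ and ends with the reversed body of $g$ in the right copy $(i,\beta)$. We show, by induction from the inputs, that $z_g\in L(\mathcal T)$ iff $g$ has value 1, and $z_g\in L(\mathcal F)$ iff $g$ has value 0.

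- If $g$ is an input gate, then $z_g$ begins and ends with $\top$ or $\bot$. Only the rules mentioning these symbols can apply, and they compute the product of the two entries.
- If $g$ is a NAND gate with arguments $g_1,g_2$, then $z_g$ begins and ends with a digit, so only the other rules can apply. For $c\in\{1,2\}$, the word $z_g$ has exactly one prefix in $L(\mathcal J_c)$, which ends with the head of $g_c$. Symmetrically, it has exactly one suffix in $L(\overline{\mathcal J_c})$. What lies between them is $z_{g_c}$, so the rules compute the NAND.

Finally, the words of $L(\mathcal O)$ begin and end with $\mathtt{!}$. A prefix of $w$ that is followed by $\mathtt{!}$ lies in $L(\mathcal E)$ iff it ends with the factor $\mathtt{@}\,\alpha^R$ of the head of the output gate of some left copy $(i,\alpha)$ with $\alpha=x|k_i$. Symmetrically, $\overline{\mathcal E}$ selects a right copy $(i',y|k_{i'})$. No word of $L(\mathcal T)$ begins or ends with $\mathtt{!}$. So the remaining factor is in $L(\mathcal O)$ iff $i=i'$ and the output gate has value 1, that is, iff $i=i'$ and $Z_i=1$. ∎

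### 4.2 A context-free language

**Lemma 7.** *There is a language $L_{\mathrm{cf}}$, a concatenation of three linear context-free languages, such that, for all $K$ and $h$, some flat layout has the following property: a test word belongs to $L_{\mathrm{cf}}$ iff $Z_i=1$ for some $i$.*

*Proof.* The alphabet is $\{0,1,\mathtt{@},\mathtt{!},\#,\mathtt{;}\}$. The rules are

$$
\mathcal S\to\mathcal E\ \mathtt{!}\,\mathcal I_0\,\mathtt{!}\ \overline{\mathcal E},\qquad
\mathcal I_c\to d\ \mathcal I_{c\oplus dd'}\ d',\qquad
\mathcal I_1\to\#\,\mathcal I_0\,\#\ \mid\ \mathtt{;}\,\mathcal W\,\mathtt{;}
$$

for all $c,d,d'\in\{0,1\}$. The nonterminal $\mathcal I_0$ generates the words

$$u^1\#\cdots\#u^{r}\,\mathtt{;}\ z\ \mathtt{;}\,(v^1\#\cdots\#v^{r})^R$$

in which, for every $\mu$, the binary words $u^\mu$ and $v^\mu$ have equal length and odd inner product.

Write a flat table as a binary word, in lexicographic order of the indices. Let $U_{j_i}$ be the concatenation, over all addresses $\alpha$ of scale $i$, of the blocks

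$$\mathtt{@}\,\alpha^R\,\mathtt{!}\ u^{i,\alpha,1}\#\cdots\#u^{i,\alpha,h}\,\mathtt{;}$$

and let all other $U_j$ be empty. Define the $V_j$ in the same way from the right tables.

As in Lemma 6, $\mathcal E$ selects a left block $(i,x|k_i)$ and $\overline{\mathcal E}$ selects a right block $(i',y|k_{i'})$. Tables of different scales have different lengths. Hence the factor between the two selected symbols $\mathtt{!}$ is in $L(\mathcal I_0)$ iff $i=i'$ and $Z_i=1$. ∎

### 4.3 A language in logarithmic space

**Lemma 8.** *There is a language $L_\oplus$ decidable in deterministic logarithmic space such that, for $h=1$ and all $K$, some deep layout has the following property: a test word belongs to $L_\oplus$ iff $Z_1\oplus\dots\oplus Z_K=1$.*

*Proof.* Let $U_1=V_1=\#1^n\#1^K\#$. For $j\ge2$, let $U_j$ and $V_j$ list the entries of level $j$ of the left and right tables, respectively, in lexicographic order of $(i,\alpha,e)$. A test word determines $n$, $K$ and the instance. Let $L_\oplus$ be the set of all such test words, over all $n$ and $K$, with $Z_1\oplus\dots\oplus Z_K=1$.

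To decide $L_\oplus$, read $n$ and $K$, and reject unless $n\ge 2$ is a power of two, $K\ge1$ and $n^J\le|w|$. All addresses, indices and positions now have $O(\log|w|)$ bits. So in logarithmic space one can check the shape of $w$, locate any entry, and evaluate the sums of products defining the $Z_i$. ∎

## 5 Consequences

We now combine the witness languages with Theorem 5.

### 5.1 Separations

By Theorem 2, we may assume that all grammars are in binary normal form. For a scale $i$, let $R_{-i}$ be the union of the sets $R_{i'}$ with $0\le i'\le K$ and $i'\neq i$. The value

$$\Phi_{-i}=\Phi(\mathsf{fr}(w),R_{-i})$$

is determined by $W_i^+$.

Call $i$ *essential* for $w$ if $R_i\not\subseteq R_{-i}$. An essential scale has an item that no other zone witnesses, so at most $m$ scales are essential. Consequently:

$$\text{if }K\ge8m,\text{ then for every }n\text{ some scale is essential with probability at most }\tfrac18.\tag{3}$$

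The first two proofs use the same parameters. Given $G$ and $t$, let $K$ be the power of two with $8m\le K<16m$, and let $h=\log(4K)$. Then $q=1/(4K)>1/(64t^2|P|)$, so we can fix $t$ large enough that

$$\eta<q/4.\tag{4}$$

By Theorem 5(i), applied to the sure event, $\Pr[Z_i=1]=q+o(1)$. The union bound then gives

$$\Pr[Z_1=\dots=Z_K=0]\ge\tfrac34-o(1).\tag{5}$$

**Theorem 9.** *The complement of the conjunctive language $L_\vee$ is not conjunctive.*

*Proof.* Suppose that a conjunctive grammar $G$ generates the complement. With the layout of Lemma 6, $w\in L(G)$ iff all $Z_i$ are 0. Take $n$ large and a scale $i$ as in (3). Let $E$ be the event $\Phi_{-i}=1$.

If $w\in L(G)$ and $i$ is not essential, then $E$ holds by Lemma 4. By (5),

$$\Pr[E]\ge\tfrac34-\tfrac18-o(1)\ge\tfrac12.$$

On the other hand, $\Phi$ is monotone. So $E$ implies $w\in L(G)$, and in particular $Z_i=0$. Thus $\Delta_i(E)=q\Pr[E]\ge q/2$, which contradicts Theorem 5(ii) and (4). ∎

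**Theorem 10.** *The context-free language $L_{\mathrm{cf}}$ has no unambiguous Boolean grammar.*

*Proof.* Suppose that an unambiguous grammar $G$ generates $L_{\mathrm{cf}}$, and use the layout of Lemma 7. Write $Z=(Z_1,\dots,Z_K)$, $q_1=q$ and $q_0=1-q$. Applying Theorem 5(i) to one scale after another, we obtain, for every $z\in\{0,1\}^K$ and every scale $i$,

$$
\begin{aligned}
\Pr[Z=z]&=\prod_{i'\in[K]}q_{z_{i'}}+o(1),\\
\Pr[R_i\neq\emptyset,\ Z=z]&=\Pr[R_i\neq\emptyset,\ Z_i=z_i]\prod_{i'\ne i}q_{z_{i'}}+o(1).
\end{aligned}
$$

The products are positive constants. Hence, with $p_i(c)=\Pr[R_i\ne\emptyset\mid Z_i=c]$,

$$\Pr[R_i\neq\emptyset\mid Z=z]=p_i(z_i)+o(1).\tag{6}$$

Since $G$ is unambiguous, every item has at most one witness. So at most $m$ of the sets $R_i$ are nonempty. Choose each $z_i$ to maximise $p_i(z_i)$, and sum (6) over $i$. This gives $\sum_i\max_c p_i(c)\le m+o(1)$. As $K\ge8m$, some scale $i$ satisfies

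$$p_i(0),\ p_i(1)\le\tfrac18+o(1).$$

Let $A$ be the event that $Z_{i'}=0$ for all $i'\ne i$. Let $E$ be the event that $A$ holds and $\Phi_{-i}=1$; it is determined by $W_i^+$. If $A$ holds and $R_i=\emptyset$, then $\Phi_{-i}=Z_i$ by Lemmas 4 and 7. Using (6) and $q\le 1/8$, we get

$$
\Pr[E,\ Z_i=1]\ge\tfrac78\,q\Pr[A]-o(1),\qquad
\Pr[E]\le\bigl(q+\tfrac18\bigr)\Pr[A]+o(1)\le\tfrac14\Pr[A]+o(1).
$$

By (5), $\Pr[A]\ge\frac34-o(1)$. Therefore $\Delta_i(E)\ge\frac58\cdot\frac34\,q-o(1)$, which contradicts Theorem 5(ii) and (4) for large $n$. ∎

**Theorem 11.** *The language $L_\oplus$, which is decidable in logarithmic space, has no Boolean grammar.*

*Proof.* Suppose that $G$ generates $L_\oplus$. Fix $t$ with $\eta<1/8$, let $K=8m$ and $h=1$, and use the layout of Lemma 8. Take $n$ large and a scale $i$ as in (3). The bit

$$X=\Phi_{-i}\oplus\bigoplus_{i'\neq i}Z_{i'}$$

equals $Z_i$ whenever $i$ is not essential. Hence $\Pr[X=Z_i]\ge7/8$.

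However, $X$ is determined by $W_i^+$, and $q=1/2$. Theorem 5(ii), applied to the events $X=1$ and $X=0$, gives $\Pr[X=Z_i]\le\frac12+2\eta<\frac34$, a contradiction. ∎

**Corollary 12.** *The following statements hold.*

*(i) Boolean grammars are strictly more expressive than conjunctive grammars.*

*(ii) Unambiguous conjunctive grammars are strictly less expressive than conjunctive grammars, and likewise for Boolean grammars.*

*(iii) Neither of the two unambiguous families is closed under concatenation.*

*Proof.* Boolean languages are closed under complement, so (i) follows from Theorem 9. Point (ii) follows from Theorem 10. So does (iii), since every linear context-free language has an unambiguous conjunctive grammar [17]. ∎

**Remark 13.** The conjunctive and Boolean languages, and their unambiguous subfamilies, are closed under injective gsm mappings and under inverse gsm mappings [10]. Encoding letters by binary blocks of equal length therefore gives Theorems 9–11 over a two-letter alphabet.

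### 5.2 Temporal queries over logs of events

We use the semantics of [3, 6]. An interpretation has a fixed domain and interprets concept and role names at every integer instant. Inclusions must hold at all instants, and *rigid* roles do not change over time.

We add a finite set $\Sigma$ of *events*. These are concept names that, at each instant, hold either for all elements or for none. An *event TBox* is a finite set of inclusions

$$A\sqcap\sigma\sqsubseteq\bigcirc B,\qquad A\sqcap A'\sqsubseteq B,\qquad\exists r.A\sqsubseteq B,\qquad A\sqsubseteq\exists r.B,$$

where $\sigma\in\Sigma$, $r$ is rigid, and $A,A',B$ are concept names outside $\Sigma$. With a single event that always holds, this is the future fragment of [3] with rigid roles.

For an event TBox $\mathcal T$, let $L_{\mathcal T}(A,B)$ be the set of logs $\sigma_0\cdots\sigma_{l-1}$ such that $\mathcal T$ and the facts $A(a,0),\sigma_0(a,0),\dots,\sigma_{l-1}(a,l-1)$ entail $B(a,l)$. The following proposition adapts the two translations of [3] to arbitrary alphabets.

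**Proposition 14.** *A language is of the form $L_{\mathcal T}(A,B)$ iff it is conjunctive.*

*Proof.* Entailment is decided by the canonical model. In it, the events hold exactly as the log prescribes, the inclusions are applied exhaustively, and each application of an inclusion $D\sqsubseteq\exists r.C$ creates a fresh successor. We say that this successor is *born with $C$* at that instant, and that $a$ is born with $A$ at instant 0.

No inclusion passes information backwards in time, or to an already existing successor. So an element born with $C$ at instant $i$ satisfies no concept name outside $\Sigma$ before $i$. For $i\le j\le l$, it satisfies $D$ at instant $j$ iff $\sigma_i\cdots\sigma_{j-1}\in L_{\mathcal T}(C,D)$.

$(\Rightarrow)$ Take nonterminals $\mathcal N_{C,D}$ for all concept names $C,D\notin\Sigma$ that occur in $\mathcal T$ or in the query, with the rules

$$
\begin{aligned}
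\mathcal N_{C,C}&\to\varepsilon,\\
\mathcal N_{C,D}&\to\mathcal N_{C,D'}\,\sigma&&\text{for }D'\sqcap\sigma\sqsubseteq\bigcirc D\in\mathcal T,\\
\mathcal N_{C,D}&\to\mathcal N_{C,D'}\ \&\ \mathcal N_{C,D''}&&\text{for }D'\sqcap D''\sqsubseteq D\in\mathcal T,\\
\mathcal N_{C,D}&\to\mathcal N_{C,D'}\,\mathcal N_{E,E'}&&\text{for }D'\sqsubseteq\exists r.E,\ \ \exists r.E'\sqsubseteq D\in\mathcal T.
\end{aligned}
$$

These rules list the possible last steps in deriving $D$ for an element born with $C$. Induction on derivations, in each direction, gives $L(\mathcal N_{C,D})=L_{\mathcal T}(C,D)$.

$(\Leftarrow)$ Let $G$ be conjunctive and in binary normal form. Use its nonterminals as concept names, together with fresh names $I$ and $X_{\mathcal{BC}}$ and rigid roles $r_{\mathcal B}$. The TBox contains:

- $I\sqcap\sigma\sqsubseteq\bigcirc\mathcal A$ for every rule $\mathcal A\to\sigma$;
- $\mathcal B\sqsubseteq\exists r_{\mathcal B}.I$ and $\exists r_{\mathcal B}.\mathcal C\sqsubseteq X_{\mathcal{BC}}$ for every conjunct $\mathcal{BC}$;
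- $X_{\mathcal B_1\mathcal C_1}\sqcap\dots\sqcap X_{\mathcal B_p\mathcal C_p}\sqsubseteq\mathcal A$ for every rule $\mathcal A\to\mathcal B_1\mathcal C_1\,\&\cdots\&\,\mathcal B_p\mathcal C_p$, written with binary conjunctions and auxiliary names;
- $I\sqcap I\sqsubseteq\mathcal S$ if $\varepsilon\in L(G)$.

Starting from $I(a,0)$, every element satisfies $I$ exactly at its birth. By induction on $j-i$, an element born at $i$ satisfies $\mathcal A$ at $j$ iff $\sigma_i\cdots\sigma_{j-1}\in L(\mathcal A)$. Hence $L_{\mathcal T}(I,\mathcal S)=L(G)$. ∎

Theorems 9 and 11 now give the following.

**Corollary 15.** *Some property of logs is definable by an event TBox although its negation is not. Some property of logs decidable in logarithmic space is not definable by any event TBox.*

## 6 Discussion

Theorem 5 reduces questions about a grammar to questions about a bounded number of witnesses distributed over arbitrarily many zones. A conjunctive grammar remains sound when the witnesses of a zone are discarded, so it cannot certify that all $K$ bits are 0. An unambiguous grammar cannot keep the witnesses of different zones from colliding. No Boolean grammar can be sensitive to all $K$ bits at once. These arguments bound neither parsing time nor space, which is why they can separate classes that share a parsing algorithm.

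Three questions remain beyond the present method.

- The language $L_\vee$ is conjunctive, but our grammar for it uses intersection. We do not know whether the complement of every *context-free* language is conjunctive.
- Our proof needs many independent answers among words that differ only near their ends. It does not decide whether $\{ww\mid w\in\{0,1\}^*\}$ is conjunctive.
- The proof uses random inputs, and so does not apply to a one-letter alphabet. Closure under complement remains open for unary conjunctive languages, and thus for the future fragment of [3] without events.

## A Proof of Theorem 5

We first prove two lemmas that do not mention grammars. We then treat the cuts after zone $i$ and the cuts before it.

### A.1 Functions of small rectangle norm

For a real function $g(u,v)$ on a product of two finite sets, let $\|g\|$ be the least value of $\sum_r|c_r|$ over all representations

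$$g(u,v)=\sum_r c_r\,\varphi_r(u)\,\psi_r(v),\qquad|\varphi_r|,|\psi_r|\le1.$$

This norm is submultiplicative, and it does not increase when $u$ or $v$ is restricted to a subset. Let $u,u',v,v'$ be independent and uniform. Applying the Cauchy–Schwarz inequality twice to each term gives, for every real function $\Theta$,

$$\bigl|\mathbb E[g\,\Theta]\bigr|\le\|g\|\cdot\Bigl(\mathbb E\bigl[\Theta(u,v)\,\Theta(u',v)\,\Theta(u,v')\,\Theta(u',v')\bigr]\Bigr)^{1/4}.\tag{7}$$

The expectation on the right is always nonnegative.

**Lemma A.1.** *For all $\rho\ge1$ and $n\ge 2$ there is a polynomial $\pi_\rho$ with $\pi_\rho(0)=0$ and $\pi_\rho(c)\in[1-1/n,\,1]$ for $1\le c\le\rho$, such that the following holds. If $\nu(u,v)$ is a sum of $\rho$ products $\varphi(u)\psi(v)$ of $\{0,1\}$-valued functions, then $\pi_\rho(\nu)$ and $1-\pi_\rho(\nu)$ have norm $2^{O(\sqrt\rho\log n)}$.*

*Proof.* Let $T_d$ be the Chebyshev polynomial of degree $d=\lceil\sqrt\rho\,\log(2n)\rceil$, and put

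$$\pi_\rho(c)=1-\left(\frac{T_d\bigl(1+(1-c)/\rho\bigr)}{T_d(1+1/\rho)}\right)^2.$$

Clearly $\pi_\rho(0)=0$. For $1\le c\le\rho$, the argument in the numerator lies in $[0,1]$, where $|T_d|\le1$. Since $T_d(z)\ge\frac12(z+\sqrt{z^2-1})^d$ for $z\ge1$, the denominator satisfies

$$T_d(1+1/\rho)\ge\tfrac12(1+\rho^{-1/2})^d\ge\tfrac12\,2^{d/\sqrt\rho}\ge n.$$

This gives the required values.

The function $z=1+(1-\nu)/\rho$ has norm at most 3. The recurrence $T_{r+1}=2zT_r-T_{r-1}$ then gives $\|T_d(z)\|\le7^d$. So both norms in the statement are at most $1+49^d$. ∎

For the next lemma, fix levels $1\le\ell\le J'$. Let $u=(u_\ell,\dots,u_{J'})$ and $v=(v_\ell,\dots,v_{J'})$ consist of independent uniformly random maps $u_j,v_j\colon[n]^j\to\{0,1\}$. For $\Lambda\subseteq[n]^\ell$, let

$$f_\Lambda(u,v)=\bigoplus_{e\in[n]^{J'},\ e|\ell\,\in\Lambda}\ \prod_{j=\ell}^{J'}u_j(e|j)\,v_j(e|j).$$

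A function $g(u,v)$ with values in $[-1,1]$ is *$(j,c)$-simple* if, however the entries of levels above $j$ are fixed, the resulting function of $(u_\ell,\dots,u_j)$ and $(v_\ell,\dots,v_j)$ has norm at most $2^{c\,n^{0.8j}}$.

**Lemma A.2.** *Fix $\ell\le J'$ and $c,\gamma>0$. If $|\Lambda|\ge\gamma n^\ell$ and $g_j$ is $(j,c)$-simple for every $j$ with $\ell\le j\le J'$, then*

$$\Bigl|\mathbb E\Bigl[(-1)^{f_\Lambda}\prod_{j=\ell}^{J'}g_j\Bigr]\Bigr|\le2^{-\Omega(n^\ell)}.$$

*The implied constant and the threshold for $n$ depend only on $\ell,J',c,\gamma$.*

*Proof.* We use downward induction on $\ell$, for all $c$ and $\gamma$ simultaneously. Let $\Theta=(-1)^{f_\Lambda}\prod_{j>\ell}g_j$.

For each fixing of the levels above $\ell$, apply (7) to $g_\ell$ and $\Theta$, viewed as functions of $u_\ell$ and $v_\ell$. Then average over the fixings, using concavity of the fourth root. The quantity in the statement is at most

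$$2^{c\,n^{0.8\ell}}\,(\mathbb E\,\Xi)^{1/4}.\tag{8}$$

Here $\Xi$ is the product of four copies of $\Theta$. The copies share all levels above $\ell$, and at level $\ell$ they take the pairs $(u_\ell,v_\ell)$, $(u'_\ell,v_\ell)$, $(u_\ell,v'_\ell)$ and $(u'_\ell,v'_\ell)$.

Say that $e\in\Lambda$ *survives* if $u_\ell(e)\ne u'_\ell(e)$ and $v_\ell(e)\neq v'_\ell(e)$. The elements of $\Lambda$ survive independently, each with probability $1/4$. The sum modulo 2 of the four products $u_\ell(e)v_\ell(e)$, $u'_\ell(e)v_\ell(e)$, $u_\ell(e)v'_\ell(e)$ and $u'_\ell(e)v'_\ell(e)$ is 1 exactly when $e$ survives.

In the base case, $\ell=J'$. Then $\Xi$ is $-1$ raised to the number of survivors. So $\mathbb E\,\Xi=2^{-|\Lambda|}$, and (8) is $2^{-\Omega(n^\ell)}$.

For the induction step, let $\ell<J'$ and fix $u_\ell,u'_\ell,v_\ell,v'_\ell$. Let $\Lambda'\subseteq[n]^{\ell+1}$ consist of the one-letter extensions of the survivors. Then

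$$\Xi=(-1)^{f_{\Lambda'}}\prod_{j>\ell}g'_j,$$

where $g'_j$ is a product of four restrictions of $g_j$, and hence is $(j,4c)$-simple.

By Hoeffding's inequality, at least $|\Lambda|/8$ elements survive, except with probability $\exp(-|\Lambda|/32)$. When they do, $|\Lambda'|\ge(\gamma/8)n^{\ell+1}$, and the induction hypothesis applies. In the remaining case we use $|\Xi|\le1$. Altogether,

$$\mathbb E\,\Xi\le\exp(-\gamma n^\ell/32)+2^{-\Omega(n^{\ell+1})},$$

and again (8) is $2^{-\Omega(n^\ell)}$. ∎

### A.2 The cuts after zone $i$

Fix a scale $i$ and write $s=s_i$. An instance consists of three independent parts:

- the addresses $\alpha=x|k_i$ and $\beta=y|k_i$;
- the tables of scale $i$;
- everything else, which we denote by $\xi$.

For now, fix $\xi$ and let the tables of scale $i$ be random. All estimates will be uniform in $\xi$.

For each of the $s^2$ pairs $(\alpha,\beta)$, let $w^{\alpha\beta}$ be the resulting test word and $\mathbf Y_{\alpha\beta}$ the resulting value of $Y_i$. Together these values form a vector $\mathbf Y\in\{0,1\}^{hs^2}$.

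Let $Q$ be the vector with one bit for every pair $(\alpha,\beta)$, every item, and every nonempty ring $j+1$ with $j_i\le j<J$. This bit is 1 iff some cut in that ring witnesses that item in $w^{\alpha\beta}$. The length of $Q$ is $|Q|\le Jms^2$. The vector $Q$ determines the sets $R_{i'}$ with $i'>i$ for all the words $w^{\alpha\beta}$.

**Lemma A.3.** *Under the hypotheses of Theorem 5, $H(\mathbf Y\mid Q)\ge hs^2-o(s^2)$.*

*Proof.* For a bit $\kappa$ of $Q$ belonging to ring $j+1$, let $\nu_\kappa$ be the number of witnesses in that ring. Let $\rho\le2\rho_{j+1}$ be the number of cuts in the ring. Each of these cuts has $U_1,\dots,U_j$ entirely on its left, and the reversals of $V_1,\dots,V_j$ entirely on its right. Therefore:

> $(\ast)$ Once the entries of levels above $j$ are fixed, $\nu_\kappa$ is a sum of $\rho$ products $\varphi\psi$, where $\varphi$ is a $\{0,1\}$-valued function of the left entries and $\psi$ is a $\{0,1\}$-valued function of the right entries.

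**A noisy copy of $Q$.** In the deep case, let $\theta_\kappa=\pi_\rho(\nu_\kappa)$, with $\pi_\rho$ from Lemma A.1. In the flat case, $G$ is unambiguous, so $\nu_\kappa\in\{0,1\}$, and we let $\theta_\kappa=\nu_\kappa$.

Given the tables, draw the bits $\widetilde Q_\kappa$ independently, with $\Pr[\widetilde Q_\kappa=1]=\theta_\kappa$. Each $\widetilde Q_\kappa$ differs from $Q_\kappa$ with probability at most $1/n$. Hence

$$H(Q\mid\widetilde Q)\le\sum_\kappa H(Q_\kappa\oplus\widetilde Q_\kappa)=o(s^2).\tag{9}$$

**Parities of $\mathbf Y$ are unbiased.** We claim that, for every nonzero $\lambda\in\{0,1\}^{hs^2}$ and every value $\omega$ of $\widetilde Q$,

$$\Bigl|\mathbb E\bigl[(-1)^{\lambda\cdot\mathbf Y}\,\mathbf 1_{\widetilde Q=\omega}\bigr]\Bigr|\le2^{-\Omega(n^{j_i})}.\tag{10}$$

Choose a coordinate $(\alpha,\beta,\mu)$ at which $\lambda$ is 1. Fix all tables except $u=u^{i,\alpha,\mu}$ and $v=v^{i,\beta,\mu}$. No other coordinate of $\mathbf Y$ depends on both $u$ and $v$, so

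$$(-1)^{\lambda\cdot\mathbf Y}=(-1)^{\langle u,v\rangle}\,\varphi(u)\,\psi(v)$$

for some functions $\varphi,\psi$ with values $\pm1$. Given the tables, the probability that $\widetilde Q=\omega$ is a product with one factor for each $\kappa$, equal to $\theta_\kappa$ or $1-\theta_\kappa$. We apply Lemma A.2 with $\ell=j_i$, $J'=J_i$ and $\Lambda=[n]^{j_i}$, so that $f_\Lambda=\langle u,v\rangle$.

- *Deep case.* Let $g_J=\varphi\psi$, which has norm at most 1. For $j_i\le j<J$, let $g_j$ be the product of the at most $ms^2$ factors belonging to ring $j+1$. Fix the levels above $j$. By $(\ast)$ and Lemma A.1, and since $s\le n^{j/10}$ and $j\ge20$,

$$\log\|g_j\|=O\bigl(s^2\sqrt{\rho_{j+1}}\,\log n\bigr)=O\bigl(n^{0.2j+0.55(j+1)}\log^{3/2}n\bigr)=O(n^{0.8j}).$$

- *Flat case.* Let $g_{j_i}$ be the product of $\varphi\psi$ and all the factors. The entries of levels above $j_i$ belong to $\xi$ and are already fixed. By $(\ast)$, every factor has norm at most $1+|w|=n^{O(1)}$. Thus $\log\|g_{j_i}\|=O(s^2\log n)=O(n^{0.8j_i})$.

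In both cases each $g_j$ is $(j,c)$-simple for a constant $c$ that does not depend on the fixed tables. Lemma A.2 bounds the conditional expectation, and averaging over the fixed tables proves (10).

**Conclusion.** By Fourier inversion and (10), for all values $\mathbf y$ and $\omega$,

$$\Pr[\mathbf Y=\mathbf y,\ \widetilde Q=\omega]\le2^{-hs^2}\Pr[\widetilde Q=\omega]+2^{-\Omega(n^{j_i})}.$$

Both $|Q|$ and $hs^2$ are $O(n^{j_i/5})$. So, for large $n$,

$$\sum_\omega\max_{\mathbf y}\Pr[\mathbf Y=\mathbf y,\ \widetilde Q=\omega]\le2^{-hs^2}+2^{|Q|-\Omega(n^{j_i})}\le2^{1-hs^2}.$$

By (1), $H(\mathbf Y\mid\widetilde Q)\ge hs^2-1$. The lemma follows from (9) and the inequality $H(\mathbf Y\mid Q)\ge H(\mathbf Y\mid\widetilde Q)-H(Q\mid\widetilde Q)$. ∎

### A.3 The cuts before zone $i$, and the end of the proof

Keep $i$ and $\xi$ fixed. The cuts in zones $0,\dots,i-1$ have depth at most $D=D_{j_{i-1}}$. Since $s=n^{2j_{i-1}}$,

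$$D=O(n^{1.1j_{i-1}}\log n)=o(s).$$

For part (i) of the theorem, let $\tau=k$ and $W=W_i$. For part (ii), let $\tau=t$ and $W=W_i^+$. In both cases, the cuts before zone $i$ on which $W$ depends have depth in $[\tau,D]$.

Consider the words obtained from some $w^{\alpha\beta}$ by deleting $p$ symbols at one end and $b$ symbols at the other, where $\tau\le p\le D$ and $0\le b<t$. Deleting $p$ symbols erases $\min(p,k_i)$ bits of one address. We can therefore index these words by the choice of end, the numbers $p$ and $b$, the remaining bits of that address, and the other address. The number of indices is at most

$$2t\sum_{p=\tau}^{D}s\cdot\max(2^{-p}s,\,1)\le2ts\,(2^{1-\tau}s+D).$$

Let $M$ list, for each index, the set of nonterminals that generate the corresponding word. Then

$$H(M)\le\bigl(4|N|\,t\,2^{-\tau}+o(1)\bigr)s^2.\tag{11}$$

We claim that the value of $W$ for $w^{\alpha\beta}$ is determined by $\alpha$, $\beta$, $\xi$, $Q$ and $M$.

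- The frame and the bits $Z_{i'}$ with $i'\ne i$ are determined by $\alpha$, $\beta$ and $\xi$.
- The sets $R_{i'}$ with $i'>i$ are determined by $\alpha$, $\beta$ and $Q$.
- A cut of depth in $[\tau,D]$ divides $w^{\alpha\beta}_{a,b}$ into a short part and a long part. The short part is a factor of $xU_1\cdots U_{j_{i-1}}$ or of $(yV_1\cdots V_{j_{i-1}})^R$. These words do not depend on the tables of scale $i$, so the short part is determined by $\alpha$, $\beta$ and $\xi$. The nonterminals generating the long part are listed in $M$. Hence we know which items the cut witnesses.

This proves the claim.

By subadditivity of entropy, Lemma A.3 and (11), for every $\xi$,

$$\sum_{\alpha,\beta}H(\mathbf Y_{\alpha\beta}\mid Q,M)\ \ge\ H(\mathbf Y\mid Q)-H(M)\ \ge\ \bigl(h-4|N|\,t\,2^{-\tau}-o(1)\bigr)s^2.$$

Now let $\alpha$, $\beta$ and $\xi$ be random as well. The addresses are uniform and independent of $(\xi,\mathbf Y,Q,M)$, and $Y_i=\mathbf Y_{\alpha\beta}$. By the claim,

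$$H(Y_i\mid W)\ \ge\ H(Y_i\mid\alpha,\beta,\xi,Q,M)\ \ge\ h-4|N|\,t\,2^{-\tau}-o(1).$$

Let $E$ be an event determined by $W$. If $Y_i$ were uniform and independent of $W$, the event "$E$ and $Z_i=1$" would have probability $q\Pr[E]$. So (2) gives

$$\Delta_i(E)\le\sqrt{\tfrac{\ln2}{2}\bigl(4|N|\,t\,2^{-\tau}+o(1)\bigr)}.$$

For $\tau=k$ the right-hand side is $o(1)$, because $k\to\infty$. For $\tau=t$ it is at most $\eta$ for all large $n$, because $\frac{\ln2}{2}<1$. This proves both parts of Theorem 5. ∎
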